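\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{enumitem}

\newtheorem{thmain}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\bp}{\mathbf{p}}
\DeclareMathOperator{\dist}{dist}

\title{On Length Spectrum Flexibility of Smooth Dispersing Billiard Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study planar billiards outside three or more smooth convex scatterers that satisfy the non-eclipse condition. Periodic orbits explore only part of the boundary, and it has been asked whether their marked lengths determine that part. We show that they do not. Among tables whose scatterers are far enough apart, an open and dense set consists of tables that share their marked length spectrum with a continuum of other $C^\infty$ tables. The explored parts of these tables are pairwise non-congruent, and their curvatures differ at every periodic collision, including those of period two.
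\end{abstract}

\section{Introduction}

How much of a billiard table can be read from the lengths of its periodic orbits? This is the dynamical counterpart of Kac's question \cite{Kac} and, for unbounded tables, of the inverse resonance problem (see \cite{PS}). It takes a particularly clean form when the periodic orbits carry natural labels.

In this paper a \emph{table} is a domain $D=\R^2\setminus(D_1\cup\dots\cup D_m)$ with $m\ge3$. The \emph{scatterers} $D_i$ are compact and convex, with $C^\infty$ boundaries of positive curvature, and they satisfy the \emph{non-eclipse condition}: the convex hull of any two misses all the others. Tables are given the $C^\infty$ topology of their support functions. Let
$$\Sigma=\{\omega\in\{1,\dots,m\}^\Z:\ \omega_j\ne\omega_{j+1}\text{ for all }j\}.$$
Each $\omega\in\Sigma$ is the itinerary of exactly one bi-infinite billiard trajectory. This trajectory depends continuously on $\omega$, and its collisions are uniformly non-tangential \cite{Morita,PS}. The \emph{marked length spectrum} assigns to each periodic itinerary the length of its trajectory. The following results are known.
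\begin{itemize}
\item For analytic tables in which $D_1\cup D_2$ has two axes of symmetry, the marked length spectrum generically determines the table \cite{DKL}.
\item For analytic tables without symmetry, Osterman \cite{Osterman} showed that it determines the collision map near a homoclinic orbit up to analytic conjugacy, and that it determines a third scatterer once two are known. He conjectured that such a conjugacy forces the tables to be isometric.
\item For smooth tables, Florio and Leguil \cite{FlL} showed that it determines the collision map on the trapped set up to a conjugacy that is smooth in the sense of Whitney.
\item For closed hyperbolic systems there is full rigidity in the smooth category. The marked length spectrum determines a negatively curved surface \cite{Croke,Otal}, and an enriched version of it determines a finite horizon Sinai billiard \cite{FiL}.
\end{itemize}

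Let the \emph{explored set} $E(D)\subset\partial D$ consist of all collision points of bi-infinite trajectories. A smooth table can be modified away from $E(D)$ without affecting any periodic orbit. The meaningful form of the smooth problem, raised in the introduction of \cite{DKL}, is therefore whether the marked length spectrum determines the table \emph{on the explored set}. The results above point toward a positive answer. An early version of \cite{FlL} drew geometric conclusions from the smooth conjugacy, but that part was withdrawn because of an error.

We show that the answer is negative. Let $\kappa_{\min}$ be the least curvature of $\partial D$ and $d_{\min}$ the least distance between two scatterers. We call $D$ \emph{sparse} if
\begin{equation}\label{sparse}
2\,\kappa_{\min}\,d_{\min}>(m-1)^{10}.
\end{equation}
This is an open condition, and scatterers of any given shapes satisfy it once they are placed far enough apart. Let $\mathcal K(D)$ be the set of values of the curvature of $\partial D$ at the collision points of periodic orbits.

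\begin{thmain}\label{th:main}
Fix $m\ge3$. For every $D$ in an open and dense subset of the sparse tables, there are sparse tables $D^\alpha$, $\alpha\in\{0,1\}^\N$, such that:
\begin{enumerate}[label=(\alph*)]
\item every $D^\alpha$ has the same marked length spectrum as $D$;
\item the sets $\mathcal K(D)$ and $\mathcal K(D^\alpha)$, $\alpha\in\{0,1\}^\N$, are pairwise disjoint;
\item no two of the explored sets $E(D)$ and $E(D^\alpha)$, $\alpha\in\{0,1\}^\N$, are congruent.
\end{enumerate}
\end{thmain}

\begin{thmain}\label{th:local}
For every $D$ in a residual subset of the sparse tables, such a family exists in every $C^\infty$ neighborhood of $D$.
\end{thmain}

By \cite{FlL}, the collision maps of all these tables are smoothly conjugate on their trapped sets. So the smooth analogue of Osterman's conjecture is false, even when restricted to the explored set. Analytic tables are dense in the open set of Theorem \ref{th:main}, so it is not enough that one of the two tables be analytic. The conjecture for two analytic tables is not decided here.

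Theorem \ref{th:main}(b) contradicts Corollary C of \cite{BDKL}, which states that the marked length spectrum determines the curvatures at points of period two. That statement is derived from a dependence on the parity of $n$ in the leading exponential term of the lengths of the orbits $3(12)^n1$. The expansion in \cite[Section 4]{Osterman} has no such dependence. The reason is that multiplying the displacements on one scatterer by a suitable constant, and dividing those on the other by the same constant, makes the quadratic part of the length the same on both.

The closest non-rigidity results we know are those of Buhovsky and Kaloshin \cite{BK} for convex billiards and of Li \cite{Li} for standard maps. They preserve the lengths or actions of one sequence of periodic orbits, whereas we must preserve those of a whole horseshoe.

The proof has four steps. In Sections \ref{sec:traj} and \ref{sec:conj} we allow the shape of a scatterer to depend on the itinerary of the particle hitting it, and we write isospectrality as a conjugacy equation. Such a virtual table can be turned into a true one if different itineraries hit the boundary at sufficiently separated points. In Section \ref{sec:linear} we solve the linearized equation to any order, and we find approximate solutions of the homogeneous equation that pull collision points apart. In Section \ref{sec:start} we produce a dense family of open sets of tables with enough separation to begin. In Section \ref{sec:newton} we run a Newton scheme in which each step also creates the separation that later steps need.

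Several ideas come from elsewhere. That perturbations at several collisions can imitate a general Hamiltonian perturbation is familiar from the jet perturbation theorem of \cite{Bessa} and from Glutsyuk's density theorem \cite{Glutsyuk}. The iteration is of Nash--Moser type \cite{Moser}. The random choice of parameters follows the proof that typical projections of a thin set have H\"older inverses \cite{HK}.

\section{Trajectories and Separation}\label{sec:traj}

Fix a sparse table $D^\circ$ and put $\vartheta=(m-1)^{-10}$. The letters $c$ and $C$ denote positive constants that depend only on $D^\circ$ and may change from line to line, and $\varepsilon_0$ is a sufficiently small such constant. Let $\gamma:\T=\T_1\sqcup\dots\sqcup\T_m\to\partial D^\circ$ be the counter-clockwise arc length parametrization, and let $\nu$ be the unit normal pointing out of the scatterers. A small function $b$ on $\T$ defines the table bounded by $\gamma^b=\gamma+b\nu$, which we also call $b$. All tables near $D^\circ$ arise in this way.

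Let $\sigma$ be the shift on $\Sigma$ and put $\bar\omega_j=\omega_{-j}$. A family of functions $g=(g_\omega)_{\omega\in\Sigma}$ has \emph{range} at most $\ell$ if $g_\omega$ depends only on $\omega_{-\ell},\dots,\omega_\ell$. We write $\|g\|_j=\sup_\omega\|g_\omega\|_{C^j}$.

\begin{definition}
A \emph{virtual table} is a family $\beta_\omega\in C^\infty(\T_{\omega_0})$ of finite range with $\beta_{\bar\omega}=\beta_\omega$. We put
$$L^\beta_\omega(s,s')=|\gamma^{\beta_{\sigma\omega}}(s')-\gamma^{\beta_\omega}(s)|.$$
A sequence $s_j\in\T_{\omega_j}$ is \emph{critical} for $\beta$ and $\omega$ if all partial derivatives of the formal sum $\sum_jL^\beta_{\sigma^j\omega}(s_j,s_{j+1})$ vanish.
\end{definition}

True tables are the virtual tables of range $0$. All tables and virtual tables that we use have $C^4$ norm at most $4\varepsilon_0$.

Consider a trajectory of $D^\circ$ with angles of incidence $\varphi_j$, curvatures $\kappa_j$ and flight lengths $1/\mu_j$. The Hessian of the formal sum along it is $\mathsf C\M\mathsf C$, where $\mathsf C=\operatorname{diag}(\cos\varphi_j)$ and $\M$ is symmetric and tridiagonal with
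$$\M_{j,j+1}=\mu_j,\qquad \M_{jj}=\mu_{j-1}+\mu_j+2\kappa_j/\cos\varphi_j.$$
By (\ref{sparse}) we have, with a uniform margin,
\begin{equation}\label{dominant}
\M_{jj}>\mu_{j-1}+\mu_j+\vartheta^{-1}\max(\mu_{j-1},\mu_j).
\end{equation}
Call a symmetric tridiagonal matrix \emph{dominant} if its entries on the three diagonals lie in $[c,C]$ and satisfy (\ref{dominant}), with $\mu_j=\M_{j,j+1}$. If a symmetric tridiagonal matrix $\mathcal H$ is within $C\varepsilon_0$ of the Hessian above, then $\mathsf C^{-1}\mathcal H\mathsf C^{-1}$ is dominant.

\begin{lemma}\label{lem:matrix}
Let $\M$ be dominant.
\begin{enumerate}[label=(\alph*)]
\item If $(\M J)_j=0$ and $|J_{j\mp1}|\le|J_j|$, then $|J_{j\pm1}|\ge\vartheta^{-1}|J_j|$ and $J_jJ_{j\pm1}\le0$.
\item $\M$ has an inverse of norm at most $C$ on bounded sequences. The column $g_j=(\M^{-1})_{j0}$ satisfies $g_{\pm1}\le-c$, and $|g_{\pm(j+1)}|\le\vartheta|g_{\pm j}|$ for $j\ge0$.
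\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows directly from (\ref{dominant}), and invertibility follows from diagonal dominance. Since $g$ is bounded, (a) shows that $|g_j|$ is nonincreasing away from $j=0$. Applying (a) toward $j=0$ gives the decay rate and shows that the signs alternate. Row $0$ then gives $g_0\ge c$, and rows $\pm1$ give $g_{\pm1}\le-c$.
\end{proof}

By the inverse function theorem on bounded sequences, each $\beta$ and $\omega$ have a unique critical sequence within $C\varepsilon_0$ of the trajectory of $D^\circ$. It is a $C^2$ function of $\beta$, for the norm $\|\cdot\|_4$, with bounded derivatives. A nearby sequence that satisfies the critical equations up to an error $\eta$ lies within $C\eta$ of it.

For a true table $b$ the critical sequence is the billiard trajectory with itinerary $\omega$. Indeed, it obeys the law of reflection, and by convexity and the non-eclipse condition its segments cross no scatterer. We denote its state at time zero by
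$$x(\omega)=(s(\omega),r(\omega)),\qquad r(\omega)=-\partial_1L^b_\omega(s(\omega),s(\sigma\omega)).$$
Thus $x(\bar\omega)=(s(\omega),-r(\omega))$. For $\omega_0=\omega'_0$ put
$$\dist(\omega,\omega')=\min\{|x(\omega)-x(\omega')|,\ |x(\omega)-x(\bar\omega')|\}.$$
Such a pair is \emph{$\ell$-distinct} if $\omega$ agrees on $[-\ell,\ell]$ neither with $\omega'$ nor with $\bar\omega'$.

\begin{lemma}\label{lem:holder}
Let $b$ be a true table. If $\omega$ and $\omega'$ agree on $[-\ell,\ell]$, then $|x(\omega)-x(\omega')|\le C\vartheta^\ell$. If they are $\ell$-distinct, then $\dist(\omega,\omega')\ge e^{-C\ell}$.
\end{lemma}

\begin{proof}
In the first case, continuity of the trajectories of $D^\circ$ in $\omega$ shows that the two trajectories of $b$ are $C\varepsilon_0$-close for $|j|\le\ell-C$. There their difference is annihilated by an averaged Hessian, so $J=\mathsf C(s_j-s'_j)_j$ is annihilated by a dominant matrix. By (\ref{dominant}), each $|J_j|$ is at most the modulus of one of its neighbors. Lemma \ref{lem:matrix}(a) then gives $|J_0|+|J_1|\le C\vartheta^\ell$.

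The second claim holds because the collision map and its inverse are Lipschitz on a uniform neighborhood of the trapped set, and close points of that neighborhood hit the same scatterer next.
\end{proof}

\begin{definition}
A map $\omega\mapsto S(\omega)\in\T_{\omega_0}$ is \emph{$(\ell,\delta)$-separated} if $|S(\omega)-S(\omega')|\ge\delta$ for all $\ell$-distinct pairs.
\end{definition}

\begin{lemma}\label{lem:realize}
Let $S$ be $(\ell,\delta)$-separated with $\delta\le1$, and let $n$ be a virtual table of range at most $\ell$. Then there is $\hat n\in C^\infty(\T)$ that equals $n_\omega$ on the $\delta/4$-neighborhood of $S(\omega)$ for every $\omega$. Moreover $\|\hat n\|_j\le A_j\delta^{-j}\|n\|_j$, where $A_j$ depends only on $j$.
\end{lemma}

\begin{proof}
Partition $\Sigma$ according to the word on $[-\ell,\ell]$ up to reversal. The function $n_\omega$ is the same throughout each class, and the images of the classes under $S$ are at least $\delta$ apart. Multiply each function by a cutoff equal to $1$ on the $\delta/4$-neighborhood of the corresponding image and supported in its $\delta/3$-neighborhood, and add.
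\end{proof}

Separation will always be obtained from the next lemma. Call a function on $[0,1]^K$ \emph{$\tau$-steep} if it differs by at most $\tau^{1.9}$ from an affine function that has a partial derivative of modulus at least $\tau^{1.05}$.

\begin{lemma}\label{lem:select}
Let $\tau$ be small and $\vartheta^T\ge\tau$. Let $S^t$, $t\in[0,1]^K$, be maps such that:
\begin{enumerate}[label=(\roman*)]
\item $|S^t(\omega)-S^t(\omega')|\le C\vartheta^j$ whenever $j\ge T$ and $\omega,\omega'$ agree on $[-j,j]$;
\item for each $T$-distinct pair, the function $t\mapsto S^t(\omega)-S^t(\omega')$ is either $\tau$-steep or has modulus at least $3\tau^{1.8}$ everywhere.
\end{enumerate}
Let at most $\tau^{-0.7}$ further $\tau$-steep functions be given. Then for some $t$, the map $S^t$ is $(T,\tau^{1.8})$-separated and each further function has modulus at least $\tau^{1.8}$.
\end{lemma}

\begin{proof}
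Take the least $j\ge T$ with $C\vartheta^j\le\tau^{1.8}$, and choose one sequence for each word on $[-j,j]$. The number of pairs of chosen sequences is at most $m^2(m-1)^{4j}=m^2\vartheta^{-0.4j}\le C\tau^{-0.72}$. A steep function has modulus at least $3\tau^{1.8}$ outside a set of measure $8\tau^{0.75}$. So some $t$ avoids these sets for all chosen $T$-distinct pairs and for all further functions. By (i), passing from chosen sequences to arbitrary ones costs at most $2\tau^{1.8}$.
\end{proof}

\section{The Conjugacy Equation}\label{sec:conj}

Fix a true table $b$, the \emph{target}, with trajectories $x(\omega)$. Fix also a \emph{model} of $b$, that is, a virtual table $\beta^0$ such that $\beta^0_\omega=b$ near $s(\omega)$ for all $\omega$. We assume $\|b\|_4,\|\beta^0\|_4\le\varepsilon_0$. Models are needed because the high derivatives of our targets will be large, but only away from the explored set.

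A \emph{configuration} is a pair $X=(\beta,U)$. Here $\beta$ is a virtual table, and $U_\omega\in C_c^\infty(\T_{\omega_0}\times\R)$ is a family of finite range with $U_{\bar\omega}(S,-r)=-U_\omega(S,r)$. We put $X_0=(\beta^0,0)$ and assume $\|X-X_0\|_4\le2\varepsilon_0$. Differences of configurations are called \emph{increments} and are written $Y=(n,u)$.

The function $U_\omega$ generates a symplectic change of coordinates, and we now apply this change to the model. Given $(S,S')\in\T_{\omega_0}\times\T_{\omega_1}$, the equations
\begin{equation}\label{implicit}
s=S+\partial_rU_\omega(S,r),\quad s'=S'+\partial_rU_{\sigma\omega}(S',r'),\quad
r=-\partial_1L^{\beta^0}_\omega(s,s'),\quad r'=\partial_2L^{\beta^0}_\omega(s,s')
\end{equation}
have a unique solution $(s,r,s',r')$, by the contraction principle. Put
$$\tilde L_\omega(S,S')=L^{\beta^0}_\omega(s,s')-\big[r(S-s)+U_\omega(S,r)\big]+\big[r'(S'-s')+U_{\sigma\omega}(S',r')\big].$$
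The equations (\ref{implicit}) say that the right side is stationary in $(s,r,s',r')$. Hence
\begin{equation}\label{dL}
\partial_1\tilde L_\omega=-r-\partial_SU_\omega(S,r),\qquad \partial_2\tilde L_\omega=r'+\partial_SU_{\sigma\omega}(S',r').
\end{equation}
The \emph{defect} of $X$ is the family $\Phi(X)=\tilde L-L^\beta$.

Define $S(\omega)=S^X(\omega)$ by the equation $s(\omega)=S+\partial_rU_\omega(S,r(\omega))$. The \emph{base points} of $X$ are
$$z(\omega)=(S(\omega),r(\omega))\qquad\text{and}\qquad\bp(\omega)=(S(\omega),S(\sigma\omega)).$$
We have $S(\bar\omega)=S(\omega)$. By Lemma \ref{lem:holder}, $|z(\omega)-z(\omega')|\le C\vartheta^j$ if $\omega,\omega'$ agree on $[-j,j]$ and $j$ is at least the range of $U$. Let $\kappa^X(\omega)$ be the curvature of $\gamma^{\beta_\omega}$ at $S(\omega)$.

\begin{lemma}\label{lem:defect}
Let $f=\Phi(X)$, and suppose that $|f_\omega|$ and $|df_\omega|$ are at most $\eta$ at $\bp(\omega)$ for all $\omega$. Then $S_j=S(\sigma^j\omega)$ satisfies the critical equations of $\beta$ up to an error $2\eta$. If $\omega$ has period $q$, then $\sum_{j=0}^{q-1}L^\beta_{\sigma^j\omega}(S_j,S_{j+1})$ differs by at most $q\eta$ from the length of the periodic orbit $\omega$ of $b$.
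\end{lemma}

\begin{proof}
At $\bp(\omega)$ the solution of (\ref{implicit}) is $(x(\omega),x(\sigma\omega))$. By (\ref{dL}), $(S_j)$ is exactly critical for $\sum\tilde L$. The brackets in the definition of $\tilde L$ cancel when summed over a period.
\end{proof}

We next linearize. Let $\mathbf e$ be the unit vector from $\gamma^{\beta_\omega}(S)$ toward $\gamma^{\beta_{\sigma\omega}}(S')$, and put $a^+_\omega=\nu(S)\cdot\mathbf e$ and $a^-_\omega=-\nu(S')\cdot\mathbf e$. Both are at least $c$ at $\bp(\omega)$. By stationarity, the derivative of $\Phi$ at $X$ in the direction $Y=(n,u)$ is
\begin{equation}\label{linear}
(\D Y)_\omega=u_{\sigma\omega}(S',r')-u_\omega(S,r)+a^+_\omega\, n_\omega(S)+a^-_\omega\, n_{\sigma\omega}(S').
\end{equation}
The derivative of $S^X(\omega)$ is
\begin{equation}\label{psi}
\dot S(\omega)=\psi_\omega(z(\omega)),\qquad\text{where}\quad\psi_\omega=-\frac{\partial_ru_\omega}{1+\partial_S\partial_rU_\omega}.
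\end{equation}
The curvature $\kappa^X(\omega)$ is a smooth function of $S,\beta_\omega,\beta'_\omega,\beta''_\omega$, and its derivative with respect to $\beta''_\omega$ is close to $-1$. So its derivative $\dot\kappa(\omega)$ satisfies
\begin{equation}\label{kappadot}
|\dot\kappa(\omega)|\ge\tfrac12|n_\omega''|-C\big(|n_\omega|+|n'_\omega|+|\dot S(\omega)|\big)\qquad\text{at }S(\omega).
\end{equation}
By Taylor's formula, $\Phi(X+Y)$ (in the $C^1$ norm), $S^{X+Y}$ and $\kappa^{X+Y}$ differ from their linearizations by at most $C\|Y\|_4^2$.

For arbitrary families, time reversal acts by
$$n^\dagger_\omega=n_{\bar\omega},\qquad u^\dagger_\omega(S,r)=-u_{\bar\omega}(S,-r),\qquad f^\dagger_\omega(S,S')=f_{\overline{\sigma\omega}}(S',S).$$
Substituting $(s',-r',s,-r)$ for $(s,r,s',r')$ in (\ref{implicit}) shows that $\Phi(X)^\dagger=\Phi(X)$ and $\D(Y^\dagger)=(\D Y)^\dagger$.

Finally we fix the scaled norms. Put
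$$|f|_{j,\rho}=\sup_\omega\ \max_{i\le j}\ \rho^i\sup_{B(\bp(\omega),\rho)}|D^if_\omega|.$$
Let $\chi$ be a smooth cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. By the Leibniz rule there are constants $B_j$, with $B_j=1$ for $j\le4$, that have the following property. If $P$ is a polynomial of degree at most $N$ with coefficients bounded by $1$, then for every $j$ the $C^j$ norms of $\chi(\xi)P(\xi)$ and $\chi(\xi)\chi(\eta)P(\xi,\eta)$ are at most $B_j$ times a constant depending only on $N$. We call $X$ \emph{$\rho$-regular} if
$$\|X-X_0\|_j\le\varepsilon_0B_j\,\rho^{4-j}\qquad\text{for all }j\ge4.$$

Let $X$ be $\rho$-regular, and magnify all variables by $1/\rho$ about the base points. Then (\ref{implicit}) becomes a system with uniformly invertible linearization, whose $C^j$ norm on unit balls is bounded in terms of $j$ and $\|\beta^0\|_{j+1}$. Its solution obeys the same kind of bound. So do the magnified functions $a^\pm$ and the norm $|\Phi(X)|_{j,\rho}$.

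\section{Solving the Linearized Equation}\label{sec:linear}

In this section $N\ge3$. The constants $C_N$ and $c_N$ depend only on $D^\circ$, on $N$, and on an upper bound for $\|\beta^0\|_{N+2}$. We assume that $X$ is $\rho$-regular, that $X$ and $\beta^0$ have range at most $\ell-N-3$, and that for a sufficiently small $c_N$,
\begin{equation}\label{standing}
\rho\le c_N,\qquad\vartheta^\ell\le\rho^2,\qquad\vartheta^\ell\le\rho'\le c_N\rho.
\end{equation}

\begin{proposition}\label{prop:inverse}
Let $f=\Phi(X)$. There is an increment $Y_0$ of range at most $\ell+N+1$ such that
$$\|Y_0\|_j\le B_jC_N\rho^{-j}|f|_{N+1,\rho}\ \text{ for all }j,\qquad|\D Y_0-f|_{1,\rho'}\le C_N(\rho'/\rho)^{N+1}|f|_{N+1,\rho}.$$
\end{proposition}

\begin{proposition}\label{prop:moves}
There are increments $Y_1,\dots,Y_K$ of range at most $\ell+2N+2$, with $K\le C_N\vartheta^{-\ell}$, such that
$$\|Y_h\|_j\le B_jC_N\rho^{-j}\ \text{ for all }j,\qquad|\D Y_h|_{1,\rho'}\le C_N(\rho'/\rho)^{N+1}.$$
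Moreover, the derivatives $\dot S_h$ and $\dot\kappa_h$ in the directions $Y_h$ have the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $\omega$ and $\omega'$ agree on $[-\ell-2N-2,\ell+2N+2]$, then for some $h$,
$$|\dot S_h(\omega)-\dot S_h(\omega')|\ge c_N\dist(\omega,\omega')^2-C_N\rho^{-2}|S(\omega)-S(\omega')|.$$
\item For every $\omega$ there is an $h$ with $|\dot\kappa_h(\omega)|\ge c_N$.
\end{enumerate}
\end{proposition}

Both propositions rest on one construction, which we describe first.

\paragraph{Coordinates along an orbit.}
Let $W$ be a word on $[-\ell',\ell']$ with $\ell'\ge\ell$, and let $[W]\subset\Sigma$ be its cylinder. Choose $\omega^W\in[W]$, taking it palindromic if $W$ is. At time $i$ use the coordinates
$$\zeta_i=(\xi_i,\eta_i)=\big((S,r)-z(\sigma^i\omega^W)\big)/\rho.$$
Since $\partial_1\partial_2L\ge c$ along trajectories, both $(S,r)$ and $(S',r')$ are charts near $\bp(\sigma^i\omega^W)$. They identify a neighborhood of the base point at time $i$ with one at time $i+1$. For $-3\le i\le N+2$ we may therefore regard any function at time $i$, or on a step between two of these times, as a function of $\zeta_0$ on a ball of radius $c_N$. These changes of coordinates and their inverses have $C^{N+1}$ norm at most $C_N$.

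Let $\Lambda_i$ be the linear part of $\xi_i$ as a function of $\zeta_0$. By (\ref{dL}), the sequences $(\Lambda_i(\zeta))_i$ are the solutions of the three-term recurrence given by the Hessian of $\sum\tilde L$. This Hessian is within $C\varepsilon_0$ of that of $D^\circ$. Let $V^i$ be the solution with $V^i_i=0$ and $V^i_{i+1}=1$. By Lemma \ref{lem:matrix}(a), $|V^i_j|\ge c$ for $j\ne i$. The signs of $V^i_j$ alternate on each side of $i$, and $V^i_{i-1}<0$. In particular,
\begin{equation}\label{wedge}
|\Lambda_i|\le C_N,\qquad|\Lambda_i\wedge\Lambda_j|\ge c_N\quad(i\ne j).
\end{equation}
By the Vandermonde formula, any $d+1$ of the powers $\Lambda_i^d$ form a basis of the homogeneous polynomials of degree $d\le N$, with condition number at most $C_N$.

\paragraph{Chains.}
Write $a_i^\pm$ for the coefficients in (\ref{linear}) on the step from $i$ to $i+1$. Put $a_i=a_i^++a^-_{i-1}$, so that $a_i(0)\ge c$. The input of a chain is a starting time $i_0$, a polynomial $P_{i_0}$, and a function $g$ on the step from $0$ to $1$. We use two kinds:
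\begin{itemize}
\item a \emph{correcting chain} has $i_0=0$, $P_0=0$ and $g=f_{\omega^W}$;
\item a \emph{free chain of degree $d\in\{2,3\}$} has $i_0=1-d$, $P_{i_0}(\xi)=\xi^d$ and $g=0$.
\end{itemize}
Let $i_1=i_0+N+1$. We seek polynomials $P_{i_0+1},\dots,P_{i_1}$ of degree at most $N$, with monomials of degree $j$ occurring only in the first $j+1$ of them, such that
\begin{equation}\label{ridge}
\sum_{i=i_0}^{i_1}a_iP_i(\xi_i)=g+O(|\zeta_0|^{N+1}).
\end{equation}
In degree $j$ the new unknowns multiply $a_i(0)\Lambda_i^j$ for $j+1$ values of $i$. So (\ref{ridge}) has a unique solution, found degree by degree. For $i_0\le i\le i_1$ define
$$v_i=\mathbf 1_{i\ge1}\,g-\sum_{k=i_0}^{i-1}a_kP_k(\xi_k)-a^-_{i-1}P_i(\xi_i),$$
and put $v_i=P_i=0$ for all other $i$. Substitution, together with (\ref{ridge}) when $i=i_1$, gives
\begin{equation}\label{telescope}
v_{i+1}-v_i+a_i^+P_i(\xi_i)+a_i^-P_{i+1}(\xi_{i+1})=\mathbf 1_{i=0}\,g+O(|\zeta_0|^{N+1}).
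\end{equation}
Replace $v_i$ by its Taylor polynomial of degree $N$ in $\zeta_i$; this preserves (\ref{telescope}). The coefficients of $P_i$ and $v_i$, and the $C^{N+1}$ norm of the remainder in (\ref{telescope}), are at most $C_N|f|_{N+1,\rho}$ for a correcting chain and at most $C_N$ for a free chain.

Now define a pair $Z^W=(n,u)$ by
$$n_\omega=\sum_{i:\ \sigma^{-i}\omega\in[W]}\chi(\xi_i)P_i(\xi_i),\qquad
u_\omega=\sum_{i:\ \sigma^{-i}\omega\in[W]}\chi(\xi_i)\chi(\eta_i)v_i(\zeta_i).$$
It has range at most $\ell'+N+1$. Suppose $\sigma^{-i}\omega\in[W]$ with $i_0-1\le i\le i_1$. Then $\omega$ and $\sigma^i\omega^W$ have the same coefficients in (\ref{linear}), by our assumption on ranges, and their base points are within $C_N\vartheta^\ell$ of each other. By (\ref{standing}), the cutoffs equal $1$ throughout $B(\bp(\omega),\rho')$. On this ball, $(\D Z^W)_\omega$ is therefore the sum of the left sides of (\ref{telescope}) over all $i$ with $\sigma^{-i}\omega\in[W]$. Each remainder contributes at most $C_N(\rho'/\rho)^{N+1}$ to the norm $|\cdot|_{1,\rho'}$, multiplied by $|f|_{N+1,\rho}$ in the case of a correcting chain.

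\begin{proof}[Proof of Proposition \ref{prop:inverse}]
Let $Z$ be the sum of the pairs $Z^W$ given by the correcting chains of all words $W$ on $[-\ell,\ell]$. For each $\omega$ and $i$, exactly one word has $\sigma^{-i}\omega\in[W]$. So each function in $Z$ is a sum of at most $N+2$ terms, and $(\D Z)_\omega$ equals $f_\omega$ plus at most $N+3$ remainders. Since $f^\dagger=f$, the increment $Y_0=\frac12(Z+Z^\dagger)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moves}]
Put $\ell_2=\ell+N+1$. The $Y_h$ are the increments $\frac12(Z^W+(Z^W)^\dagger)$ given by
\begin{itemize}
\item the free chains of degree $2$, for all words $W$ on $[-\ell_2,\ell_2]$, and
\item the free chains of degree $3$, for all palindromic words $W$ on $[-\ell,\ell]$.
\end{itemize}
Only (a) and (b) remain to be checked.

In a free chain of degree $d$, all $P_i$ and $v_i$ vanish to order $d$ at the origin. The terms of degree $d$ in (\ref{ridge}) form a relation
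\begin{equation}\label{relation}
\sum_{i=1-d}^{2}e_i\Lambda_i^d=0,\qquad e_{1-d}\ge c,
\end{equation}
where $e_i/a_i(0)$ is the coefficient of $\xi^d$ in $P_i$. This coefficient is zero for $i>2$. The direction $\partial/\partial\eta_i$ spans the kernel of $\Lambda_i$, and on this line the leading part of $v_i$ equals $-\sum_{k<i}e_k\Lambda_k^d$. By (\ref{relation}), it follows that
\begin{equation}\label{vertical}
\partial_{\eta_i}^dv_i(0)=0\qquad\text{for }|i|\ge2.
\end{equation}

We claim that $|\partial_{\eta_0}^dv_0(0)|\ge c_N$. For $d=2$, the leading part of $v_0$ on the kernel of $\Lambda_0$ is $-e_{-1}\Lambda_{-1}^2$, and (\ref{wedge}) applies. For $d=3$, the sequence $\omega^W$ is palindromic, so $\Lambda_{\pm i}=p_i\xi_0\pm q_i\eta_0$ for $i=1,2$. The three cubics $\Lambda_2^3+\Lambda_{-2}^3$, $\Lambda_1^3+\Lambda_{-1}^3$ and $\Lambda_0^3$ are even in $\eta_0$, so they are linearly dependent. Since the relation (\ref{relation}) is unique up to a factor, $e_{-i}=e_i$. Its coefficient of $\xi_0\eta_0^2$ gives $e_2p_2q_2^2+e_1p_1q_1^2=0$. Hence the coefficient of $\eta_0^3$ in $v_0$ is
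$$e_2q_2^3+e_1q_1^3=e_2q_2^2\,\frac{p_1q_2-p_2q_1}{p_1}.$$
Here $p_1\ne0$ because $\Lambda_1\wedge\Lambda_{-1}\ne0$. By (\ref{wedge}), the modulus of this coefficient is at least $c_N$, which proves the claim.

Now let $\omega\in[W]$, and let $(n,u)$ be the increment obtained from $W$. The terms of $n_\omega$ and $u_\omega$ correspond to the times $i$ for which $\sigma^{-i}\omega$ or $\sigma^{-i}\bar\omega$ lies in $[W]$. \emph{The times $i=\pm1$ never occur}, since they would force $W_{\pm1}=\omega_0=W_0$. Let $\mathcal B$ be the ball of radius $C\vartheta^\ell$ about $z(\omega)$. Each term of $u_\omega$ is a polynomial on $\mathcal B$, and it vanishes to order $d$ at a point within $C_N\vartheta^\ell\le C_N\rho^2$ of $z(\omega)$. So on $\mathcal B$ we have $\rho^j|D^ju_\omega|\le C_N\rho$ for $j<d$. By (\ref{vertical}), only the terms with $i=0$ contribute more than $C_N\rho$ to $\rho^d\partial_r^du_\omega$.

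To prove (a), write $z(\omega)=(S,r)$ and $z(\omega')=(S',r')$. Both points lie in $\mathcal B$, and $\psi_\omega=\psi_{\omega'}$ for every $Y_h$. We may assume that $|S-S'|\le\frac14\dist(\omega,\omega')$, since otherwise the right side of (a) is negative. The definition of $S(\omega)$ gives $|x(\omega)-x(\omega')|\le2|S-S'|+2|r-r'|$, so
\begin{equation}\label{rgap}
|r-r'|\ge\tfrac14\dist(\omega,\omega').
\end{equation}
Also $|\partial_S\psi_\omega|\le C_N\rho^{-2}$. By (\ref{psi}), it therefore suffices to find an increment for which $|\psi_\omega(S,r)-\psi_\omega(S,r')|\ge c_N\dist(\omega,\omega')^2$.

Suppose that the word $W$ of $\omega$ on $[-\ell_2,\ell_2]$ is not palindromic. We use its chain of degree $2$. There is exactly one term with $i=0$. By the claim and (\ref{psi}), $|\partial_r\psi_\omega|\ge c_N$ on $\mathcal B$, and (\ref{rgap}) finishes this case.

Suppose instead that this word is palindromic. We use the chain of degree $3$ of the word of $\omega$ on $[-\ell,\ell]$. Its increment has range at most $\ell_2$, so $u_\omega=u_{\bar\omega}$ and $U_\omega=U_{\bar\omega}$. These functions are then odd in $r$, and $\psi_\omega$ is even in $r$. There are two terms with $i=0$, and they contribute equally to $\partial_r^3u_\omega$. Thus $|\partial_r^2\psi_\omega|\ge c_N$ on $\mathcal B$, which contains the points $(S,\pm r)$ and $(S,\pm r')$. Consequently
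$$|\psi_\omega(S,r)-\psi_\omega(S,r')|\ge c_N|r-r'|\,|r+r'|.$$
In this case (\ref{rgap}) applies also to $\bar\omega'$, so both factors are at least $\frac14\dist(\omega,\omega')$. This proves (a).

To prove (b), we use the chain of degree $2$ of the word of $\omega$ on $[-\ell_2,\ell_2]$. Only terms with $i=0$ or $i=2$ contribute more than $C_N\rho$ to $\rho^2n''_\omega(S(\omega))$, and a term with $i=0$ is present. Polarizing (\ref{relation}) on the solutions $V^1,V^2$ and on the solutions $V^{-1},V^1$ gives
$$e_{-1}V^1_{-1}V^2_{-1}+e_0V^1_0V^2_0=0,\qquad e_0V^{-1}_0V^1_0+e_2V^{-1}_2V^1_2=0.$$
The first identity shows that $|e_0|\ge c_N$. In the second, $V^1_0$ is negative and the other three values are positive, so $e_0$ and $e_2$ have the same sign. Hence $|n''_\omega(S(\omega))|\ge c_N\rho^{-2}$. The other terms in (\ref{kappadot}) are at most $C_N\rho^{-1}$, and (b) follows.
\end{proof}

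\section{Constructing Separated Tables}\label{sec:start}

The iteration needs a target that is already separated, with an exponent that does not deteriorate as we ask for more smoothness. We first obtain separation with an exponent that does deteriorate, and then improve it using Proposition \ref{prop:moves}.

\begin{lemma}\label{lem:bumps}
Let $N\ge3$. For all large $\ell$ there is a true table $b$ with $\|b\|_{N+2}\le e^{-\ell}$ whose map $s$ is $(\ell,e^{-CN\ell})$-separated.
\end{lemma}

\begin{proof}
Write $s_j$ and $s'_j$ for the trajectories of $D^\circ$ with itineraries $\omega$ and $\omega'$. The state $x(\omega)$ is a Lipschitz function of $(s_0,s_1)$. By Lemma \ref{lem:holder}, there is therefore a $w=e^{-C\ell}\le\vartheta^\ell$ with the following property: if the pair is $\ell$-distinct and $|s_0-s'_0|\le w$, then each of $s_{\pm1}$ is farther than $20w$ from each of $s'_{\pm1}$.

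Fix a smooth $\phi$ supported in $[-10,10]$ with $-\frac14\le\phi'\le1$ and $\phi'=1$ on $[-1,1]$. Let $y$ run through a maximal $w$-separated subset of $\T$, and put
$$n_y(s)=w\,\phi\big((s-y)/w\big),\qquad\tau=w^{100N},\qquad b^t=\tau\sum_yt_yn_y,\qquad t_y\in[0,1].$$
For large $\ell$ we have $\|b^t\|_{N+2}\le e^{-\ell}$ and $\|b^t\|_4\le\tau^{0.98}$. So the collision point $s^t(\omega)$ of $b^t$ is within $C\tau^{0.98}$ of $s_0$ and within $C\tau^{1.96}$ of its linearization in $t$.

The variation $\dot s$ of the trajectory in the direction $n_y$ solves $(\M\mathsf C\dot s)_j=2n_y'(s_j)+O(w)$. Hence
$$\dot s_0=\sum_j\lambda_jn_y'(s_j)+O(w),\qquad\lambda_j=2g_j/\cos\varphi_0,$$
with $g$ as in Lemma \ref{lem:matrix}(b). Define $\lambda'_j$ in the same way for $\omega'$.

Consider an $\ell$-distinct pair with $|s_0-s_0'|\le w$. By symmetry we may assume that $|\lambda_1|$ is the largest of the four numbers $|\lambda_{\pm1}|$, $|\lambda'_{\pm1}|$. Choose $y$ within $w$ of $s_1$. Then $n_y'(s_1)=1$, and $n_y$ vanishes near $s_0$, $s_0'$ and $s'_{\pm1}$. Since $\lambda_1$ and $\lambda_{-1}$ have the same sign,
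$$|\dot s_0-\dot s_0'|\ge|\lambda_1|\Big(1-\frac14-\frac{4\vartheta}{1-\vartheta}\Big)-Cw\ge c.$$
So $s^t(\omega)-s^t(\omega')$ is $\tau$-steep. All other $\ell$-distinct pairs stay at least $w/2$ apart. Lemma \ref{lem:select} with $T=\ell$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:start}
For each $Q\ge4$ there is an $A\ge1$ with the following property. For all $M\ge4$ and $\varepsilon\in(0,\varepsilon_0)$, there are an integer $T\ge1/\varepsilon$ and a nonempty open set of true tables $b$ such that:
\begin{enumerate}[label=(\alph*)]
\item $\|b\|_Q\le\varepsilon$, and the map $s$ is $(T,e^{-AT})$-separated;
\item $b$ has a model $\beta^0$ of range at most $T/M$, with $\|\beta^0\|_M\le\varepsilon$, such that $\beta^0_\omega=b$ on the $e^{-AT}$-neighborhood of $s(\omega)$ for all $\omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:holder} there is a $\theta\in(0,1)$, depending only on $D^\circ$, such that for $T=\lfloor\theta N\ell\rfloor$ all $T$-distinct pairs have $\dist\ge\vartheta^{N\ell/4}$. Fix $N\ge\max(Q,3M/\theta)$ and let $\ell$ be large, so that $T\ge2M\ell$. Lemma \ref{lem:bumps} gives a table $b_1$ with $\|b_1\|_{N+2}\le e^{-\ell}$ whose map $s$ is $(2\ell,\delta)$-separated, where $\delta=e^{-CN\ell}\le\vartheta^{N\ell}$.

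Apply Proposition \ref{prop:moves} with $b_1$ as both target and model, and with $X=X_0$, $\rho=c_N$ and $\rho'=\vartheta^\ell$. We obtain increments $Y_h=(n_h,u_h)$ of range at most $2\ell$. Put
$$\tau=\delta^{100Q},\qquad n^t=\tau\sum_ht_hn_h,\qquad t\in[0,1]^K.$$
Then $\|n^t\|_N\le\tau^{0.99}$. Lemma \ref{lem:realize}, applied to the map $s$, gives functions $\hat n^t$ with $\|\hat n^t\|_Q\le A_Q\tau^{0.98}$. The critical sequences of the virtual table $b_1+n^t$ are within $C\tau^{0.99}$ of the trajectories of $b_1$, and $C\tau^{0.99}<\delta/8$. So they are the trajectories $s^t$ of the true table $b^t=b_1+\hat n^t$. They are within $C\tau^{1.98}$ of their linearizations in $t$.

We compute these linearizations. As $\lambda\to0$, the defect of $X_0+\lambda Y_h$ and its differential are at most $C_N|\lambda|\vartheta^{N\ell}+O(\lambda^2)$ at the base points. By Lemma \ref{lem:defect}, the critical sequence of $b_1+\lambda n_h$ differs from $S^{X_0+\lambda Y_h}$ by at most a constant times this amount. Hence
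$$\partial_{t_h}s^t(\omega)\big|_{t=0}=\tau\big(\dot S_h(\omega)+O(C_N\vartheta^{N\ell})\big).$$

Consider a $T$-distinct pair. If $|s(\omega)-s(\omega')|\ge\delta$, then the two points stay at least $\delta/2$ apart for all $t$. Otherwise, after replacing $\omega'$ by $\bar\omega'$ if necessary, the sequences agree on $[-2\ell,2\ell]$. Proposition \ref{prop:moves}(a) then shows that the linearization of $s^t(\omega)-s^t(\omega')$ has a partial derivative of modulus at least
$$\tau\big(c_N\vartheta^{N\ell/2}-C_N\vartheta^{N\ell}\big)\ge\tau\delta\ge\tau^{1.05}.$$
By Lemma \ref{lem:select}, some $s^t$ is $(T,\tau^{1.8})$-separated.

Now $\log(1/\tau)=100QCN\ell$ and $T\ge\theta N\ell/2$. So $\tau^{1.8}\ge2e^{-AT}$ for an $A$ that depends only on $Q$ and $D^\circ$, and not on $N$. The model $b_1+n^t$ has range at most $2\ell\le T/M$, and it agrees with $b^t$ on the $\delta/8$-neighborhood of $s^t(\omega)$. For large $\ell$ all the required inequalities thus hold with room to spare. They persist when the same sufficiently small smooth function is added to $b^t$ and to its model.
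\end{proof}

\section{Constructing the Isospectral Tables}\label{sec:newton}

To parameters $(\tau,N)$ we attach $\rho=\tau^{2/N}$ and the least integer $\ell$ with $\vartheta^\ell\le\rho^2$. A configuration $X$ is \emph{$(\tau,N)$-good} if:
\begin{enumerate}[label=(G\arabic*)]
\item $X$ and $\beta^0$ have range at most $0.9\,\ell$;
\item $|\Phi(X)|_{0,\rho}\le\tau$;
\item $S^X$ is $(2\ell,\tau^{0.96})$-separated.
\end{enumerate}
By Lemma \ref{lem:holder} we can fix $\theta_1>0$, depending only on $D^\circ$, such that $T(\tau)=\lfloor\theta_1\log(1/\tau)\rfloor$ has two properties: $\vartheta^{T(\tau)}\ge\tau$, and all $T(\tau)$-distinct pairs have $\dist\ge\tau^{0.01}$.

\begin{proposition}\label{prop:step}
There is an $N_*$, depending only on $D^\circ$, with the following property. For each $N\ge N_*$ there is a threshold $\tau_*(N)>0$, depending only on $D^\circ$, $N$ and an upper bound for $\|\beta^0\|_{(N+1)^2}$. Let $\tau\le\tau_*(N)$, let $X$ be $\rho$-regular and $(\tau,N)$-good, and let $N_+\in\{N,N+1\}$. Let $\mathcal F\subset\Sigma\times\R$ have at most $\tau^{-0.7}$ elements. Then there is an increment $Y$ of range at most $1.1\,\ell$ such that:
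\begin{enumerate}[label=(\alph*)]
\item $\|Y\|_j\le B_j\tau^{0.99}\rho^{4-j}$ for all $j\ge4$;
\item $S^{X+Y}$ is $(T(\tau),\tau^{1.8})$-separated;
\item $|\kappa^{X+Y}(\omega)-y|\ge\tau^{1.8}$ for all $(\omega,y)\in\mathcal F$;
\item $X+Y$ is $(\tau^{1.9},N_+)$-good.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\rho_+$ and $\ell_+$ be attached to $(\tau^{1.9},N_+)$. If $N_*$ is large and $\tau$ is small, then
$$\rho^2\le\rho_+,\qquad(\rho_+/\rho)^{N+1}\le\tau^{1.7},\qquad\ell+2N+3\le1.1\,\ell\le0.9\,\ell_+,\qquad2\ell_+\le T(\tau).$$
In particular, the assumptions of Section \ref{sec:linear} hold with $\rho'=2\rho_+$. In this proof $C_N$ may also depend on the bound for $\|\beta^0\|_{(N+1)^2}$.

Let $f=\Phi(X)$. By the end of Section \ref{sec:conj}, $|f|_{N(N+1),\rho}\le C_N$. The interpolation inequality for derivatives on a ball, together with (G2), gives $|f|_{N+1,\rho}\le C_N\tau^{1-1/N}$. With the increments of Propositions \ref{prop:inverse} and \ref{prop:moves}, put
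$$Y^t=-Y_0+\tau\sum_{h=1}^Kt_hY_h,\qquad t\in[0,1]^K.$$
Since $K\le C_N\rho^{-2}$, we have $\|Y^t\|_j\le B_jC_N\tau^{1-13/N}\rho^{4-j}$. This gives (a) for every $t$.

It follows that $\Phi$, $S$ and $\kappa$ at $X+Y^t$ are within $C\tau^{1.98}$ of their linearizations, and that the base points move by at most $C\tau^{0.99}<\rho_+$. On the balls of radius $2\rho_+$ about the old base points,
$$|\Phi(X+Y^t)|\le|f+\D Y^t|+C\tau^{1.98}\le C_NK\tau^{1-1/N}\tau^{1.7}+C\tau^{1.98}\le\tau^{1.9}.$$
So $X+Y^t$ satisfies (G1) and (G2) for the new parameters.

It remains to choose $t$. Consider a $T(\tau)$-distinct pair. If $|S(\omega)-S(\omega')|\ge\tau^{0.96}$, then the two points stay at least $3\tau^{1.8}$ apart for all $t$. Otherwise, by (G3), we may replace $\omega'$ by $\bar\omega'$ if necessary so that the sequences agree on $[-2\ell,2\ell]$. By Proposition \ref{prop:moves}(a), the linearization of $S^{X+Y^t}(\omega)-S^{X+Y^t}(\omega')$ has a partial derivative in $t$ of modulus at least
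$$\tau\big(c_N\tau^{0.02}-C_N\rho^{-2}\tau^{0.96}\big)\ge\tau^{1.05}.$$
So this difference is $\tau$-steep. By Proposition \ref{prop:moves}(b), so are the functions $\kappa^{X+Y^t}(\omega)-y$. Lemma \ref{lem:select} now gives a $t$ for which (b) and (c) hold. Finally, (b) implies (G3) for the new parameters, because $2\ell_+\le T(\tau)$ and $1.9\cdot0.96>1.8$.
\end{proof}

\begin{proposition}\label{prop:final}
Let $Q\ge4$ and $\varepsilon>0$. There is a nonempty open set of true tables $b$ with $\|b\|_Q\le\varepsilon$ such that, for each of them, there are $C^\infty$ tables $b^\alpha$ with $\|b^\alpha\|_Q\le2\varepsilon$ that satisfy (a) and (b) of Theorem \ref{th:main}.
\end{proposition}

\begin{proof}
\emph{Choice of constants.} Let $A$ be given by Proposition \ref{prop:start}, and put
$$A'=\max(8QA,4/\theta_1).$$
Fix $N_0\ge\max(N_*,40QA')$, and then $M\ge\max\big((N_0+1)^2,N_0\log(1/\vartheta)\big)$. Decreasing $\varepsilon$ as needed, take $T$, $b$ and $\beta^0$ from Proposition \ref{prop:start}. Put
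$$\tau_0=e^{-4QAT},\qquad\tau_{k+1}=\tau_k^{1.9}.$$
Since $T\ge1/\varepsilon$ and $\|\beta^0\|_M\le1$, we may assume that $\tau_0$ is as small as we like, and in particular that $\tau_0\le\tau_*(N_0)$. Let $N_{k+1}=N_k+1$ if $\tau_{k+1}\le\tau_*(N_k+1)$, and let $N_{k+1}=N_k$ otherwise. The thresholds are positive because every norm $\|\beta^0\|_j$ is finite, so $N_k\to\infty$. Let $\rho_k$ and $\ell_k$ be attached to $(\tau_k,N_k)$. Then $\rho_k$ decreases to $0$, $\ell_k\to\infty$, and $\ell_k\le5\log(1/\tau_k)/N_k$.

\emph{The iteration.} The defect of $X_0$ is zero. Our choices give $T/M\le0.9\,\ell_0$ and $2\ell_0\le T$, so $X_0$ is $(\tau_0,N_0)$-good. We apply Proposition \ref{prop:step} repeatedly. By its part (a), and since $\sum\tau_k^{0.99}\le\varepsilon_0$, every configuration obtained after $k$ steps is $\rho_k$-regular. So the process continues indefinitely.

At step $k=0,1,2,\dots$ we apply the proposition twice to each of the $2^k$ configurations at hand, producing $2^{k+1}$ new ones in succession. Enumerate the periodic sequences as $\omega^{(0)},\omega^{(1)},\dots$. In each application, let $\mathcal F$ consist of the pairs $(\omega^{(i)},\kappa^{X'}(\omega^{(j)}))$ with $i,j\le k$, where $X'$ is $X_0$ or a configuration already produced in this step. There are at most $(k+1)^22^{k+1}\le\tau_k^{-0.7}$ such pairs. In this way each $\alpha\in\{0,1\}^\N$ determines a sequence $X_{k+1}=X_k+(n_k,u_k)$, where $X_k=(\beta_k,U_k)$.

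Fix $\alpha$. The functions $S^{X_k}$ and $\kappa^{X_k}$ converge uniformly to limits $S_\infty$ and $\kappa_\infty$, and
\begin{equation}\label{tail}
|S_\infty-S^{X_{k+1}}|+|\kappa_\infty-\kappa^{X_{k+1}}|\le C\tau_{k+1}^{0.99}\le\tau_k^{1.85},\qquad|S_\infty-s|\le C\tau_0^{0.99}.
\end{equation}

\emph{Separation in the limit.} By (\ref{tail}), the map $S_\infty$ is $(T,\frac12e^{-AT})$-separated. It is also $(T(\tau_k),\frac12\tau_k^{1.8})$-separated for every $k$. Given $j>T$, take the least $k$ with $T(\tau_k)\ge j$. If $k=0$, then $\frac12\tau_0^{1.8}\ge e^{-8QAj}$. If $k\ge1$, then $j>\theta_1\log(1/\tau_{k-1})$, so $\frac12\tau_k^{1.8}=\frac12\tau_{k-1}^{3.42}\ge e^{-4j/\theta_1}$. Thus $S_\infty$ is $(j,e^{-A'j})$-separated for all $j>T$.

Consequently $S_\infty$ is $(2\ell_k,\delta_k)$-separated, where
$$\delta_k=\tfrac12\tau_0^{1/(4Q)}\ \text{ if }2\ell_k\le T,\qquad\delta_k=\tau_k^{10A'/N_k}\ \text{ if }2\ell_k>T.$$
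In both cases $\delta_k\ge\frac12\tau_k^{1/(4Q)}$.

\emph{The true table.} Apply Lemma \ref{lem:realize} to $S_\infty$ and $n_k$. We obtain functions $\hat n_k$ with
$$\|\hat n_k\|_j\le A_jB_j\,\tau_k^{0.99}(\delta_k\rho_k)^{-j}\qquad\text{for all }j\ge4.$$
For $j=Q$ this is at most $\tau_k^{1/2}$. For any fixed $j$ it is at most $\tau_k^{1/2}$ for all large $k$, because $N_k\to\infty$. Hence
$$b^\alpha=b+\sum_{k\ge0}\hat n_k$$
converges in $C^\infty$, and $\|b^\alpha\|_Q\le2\varepsilon$. For small $\varepsilon$ it is a sparse table.

By (\ref{tail}) and Proposition \ref{prop:start}(b), $b=\beta^0_\omega$ near $S_\infty(\omega)$. Also $\hat n_k=(n_k)_\omega$ near that point. So the $2$-jet of $(\beta_k)_\omega$ at $S^{X_k}(\omega)$ converges to the $2$-jet of $b^\alpha$ at $S_\infty(\omega)$.

The defects $\Phi(X_k)$ are uniformly bounded in $C^2$. By (G2), at the base points they are at most $\tau_k$ and their differentials are at most $C(\tau_k/\rho_k+\rho_k)$. Both bounds tend to zero. Passing to the limit in Lemma \ref{lem:defect}, we find that $S_\infty(\sigma^j\omega)$ is the trajectory of $b^\alpha$ with itinerary $\omega$. When $\omega$ is periodic, this trajectory has the same length as the corresponding one of $b$. This proves (a) of Theorem \ref{th:main}.

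The curvature of $b^\alpha$ at the collision $\omega$ is $\kappa_\infty(\omega)$, and that of $b$ is $\kappa^{X_0}(\omega)$. Take two different tables among $b$ and the $b^\alpha$, and periodic sequences $\omega^{(i)}$ and $\omega^{(j)}$. For large $k$, Proposition \ref{prop:step}(c) and (\ref{tail}) show that the curvature of the first table at $\omega^{(i)}$ differs from that of the second at $\omega^{(j)}$ by at least $\tau_k^{1.8}-2\tau_k^{1.85}>0$. This proves (b) of Theorem \ref{th:main}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:local}]
The table $D^\circ$, the order $Q$ and the number $\varepsilon$ were arbitrary. So every nonempty open set $\mathcal U$ of sparse tables contains a nonempty open set of tables that admit a family in $\mathcal U$ satisfying (a) and (b). Fix a metric for the $C^\infty$ topology. For each $j\ge1$, the set of tables that admit such a family within distance $1/j$ then contains an open and dense set. Any one of these sets serves for Theorem \ref{th:main}, and their intersection serves for Theorem \ref{th:local}.

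It remains to deduce (c) from (b). An explored set has no isolated points. Indeed, change an itinerary far in the past. As in Lemma \ref{lem:holder}, the difference of the two trajectories is small and solves a dominant recurrence at all positive times. It cannot vanish at time zero, since by Lemma \ref{lem:matrix}(a) it would then grow without bound or the trajectories would coincide.

Therefore $E(D)$, as a subset of the plane, determines the osculating circle of $\partial D$ at each of its points, as the limit of circles through three nearby points of $E(D)$. An isometry between two explored sets thus preserves outward normals and curvatures. It carries a periodic trajectory of the first table to a closed polygon that reflects off the outside of the scatterers of the second. By the non-eclipse condition this polygon is a periodic trajectory. The two tables would then have the same set $\mathcal K$, which contradicts (b).
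\end{proof}

\section{Conclusion and Possible Generalizations}

For smooth sparse tables, the marked length spectrum determines the dynamics on the trapped set but typically not the geometry that produces it. What makes this possible is that the trapped set is thin. Its projection to the boundary can be kept one-to-one up to time reversal, so a function of position on the boundary has as much freedom as a reversible function of the itinerary. Analytic functions admit no cutoffs, so Lemma \ref{lem:realize} has no analytic counterpart. Our results show that a proof of Osterman's conjecture must use the analyticity of both tables in an essential way, and not only to continue the boundary beyond the explored set.

The exponent in (\ref{sparse}) comes from the count in Lemma \ref{lem:select}, and we have not tried to optimize it. The natural obstruction to our method appears when the trapped set of the collision map has dimension greater than one, because its projection must then have large overlaps. This suggests the following.

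\begin{conjecture}
The conclusion of Theorem \ref{th:main} holds for a dense set of the tables whose trapped set has Hausdorff dimension less than one.
\end{conjecture}

Above this dimension it remains possible that the marked length spectrum determines the explored set.

Our families are not shown to contain paths. Along a path of tables one expects the collision points of different itineraries to cross. However, a chain needs only finitely many of the collisions of a long word, and it may be possible to choose them so as to avoid the crossings.

\begin{conjecture}
There is a continuous one-parameter family of smooth sparse tables with constant marked length spectrum and pairwise non-congruent explored sets.
\end{conjecture}

\end{document}
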